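\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\usepackage[top=3.8cm,bottom=3.8cm,right=2.9cm,left=2.9cm,twoside=false]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\ap}{\mathrm{ap}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Long progressions in quasi-random profinite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that quasi-randomness forces progressions of every length. If a finite or profinite group has no non-trivial representation of degree less than $D$, then any $k$ subsets of measure at least $C_kD^{-c_k}$ contain, in order, the terms of a progression $x,xg,\dots,xg^{k-1}$. This was known for $k\le 3$. In particular, Szemer\'edi's theorem holds with a power saving in $D$ for all finite quasi-random groups. The proof produces a procyclic subgroup along whose cosets every bounded function of mean zero is Gowers uniform of all orders. We deduce lower and upper bounds, exponential in the rank, for the progression-free measure of $\SL_n(\ZZ_p)$ and $\Sp_{2n}(\ZZ_p)$.
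\end{abstract}
\maketitle

\section{Introduction}

A progression of length $k$ in a group $G$ is a sequence $x,xg,\dots,xg^{k-1}$; it is called proper if its terms are distinct. In answering a question of Babai and S\'os~\cite{BS} on product-free sets, Gowers~\cite{Gowers} proved that if a finite group has no non-trivial representation of small degree, then any three dense subsets contain a solution of $xy=z$. He called such groups quasi-random, and asked whether a similar statement holds for progressions. Bardestani and Mallahi-Karai~\cite{BMK} extended Gowers' theorem to compact groups and applied it to $\SL_n(\ZZ_p)$, $\Sp_{2n}(\ZZ_p)$ and groups of tree automorphisms.

For $k=3$ the question has been settled. The expected count of progressions was obtained by Tao~\cite{Tao} for $\SL_d(\FF_q)$, by Peluse~\cite{Pel18} for finite simple groups, and by Bhangale, Harsha and Roy~\cite{BHR} for all finite quasi-random groups. These proofs rest on the Cauchy--Schwarz inequality, which for $k\ge4$ makes the pattern more complicated instead of simpler. Tao conjectured that his theorem extends to every length, and proved a qualitative result for $k=4$ in $\SL_2(\FF_q)$ with $g$ diagonalizable. For a single set one can also apply Szemer\'edi's theorem inside a nilpotent subgroup; see Sabatini~\cite{Sab}. By Behrend's example~\cite{Beh} this gives no power saving already in $\SL_2(\FF_p)$, and it says nothing about $k$ different sets.

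Our aim is to prove the analogue of Gowers' theorem for progressions of every length, in every finite or profinite quasi-random group, with polynomial bounds. We begin with the definitions. Profinite groups are second countable and include finite groups, and $\mu$ is the Haar probability measure. A function is called $1$-bounded if it is Borel and has modulus at most $1$.

\begin{definition}
For a non-trivial profinite group $G$, let $m(G)$ be the least degree of a non-trivial irreducible continuous complex representation. For a closed abelian subgroup $T$ and $s\ge2$, put
\[
\|f\|_{G,T,s}^{2^s}=\int_G\int_G\big\|t\mapsto f(xty)\big\|_{U^s(T)}^{2^s}\,dx\,dy,
\]
where $U^s(T)$ is the Gowers norm of order $s$ on $T$.
\end{definition}

Everything else will be deduced from our first theorem.

\begin{theorem}\label{uniform}
There are constants $C_s,c_s>0$, $s\ge2$, with the following property. Every non-trivial profinite group $G$ has a closed procyclic subgroup $T$ such that, for all $s\ge2$ and all $1$-bounded $f$ of mean zero,
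\[
\|f\|_{G,T,s}\le C_s\,m(G)^{-c_s}.
\]
\end{theorem}

It follows that progressions whose step is conjugate into $T$ are equidistributed. In the next statements $C_k,c_k>0$ depend only on $k$.

\begin{theorem}[Mixing inequality]\label{mixing}
Let $G$ and $T$ be as in Theorem~\ref{uniform}. For $k\ge2$ and $1$-bounded $f_0,\dots,f_{k-1}$,
\[
\int_G\int_T\Big|\int_G\prod_{j=0}^{k-1}f_j(xy^{-1}t^jy)\,dx-\prod_{j=0}^{k-1}\int_Gf_j\Big|\,dt\,dy\le C_k\,m(G)^{-c_k}.
\]
\end{theorem}

This gives the result we are after.

\begin{theorem}\label{main}
Let $G$ be a non-trivial profinite group, $k\ge2$, and let $A_0,\dots,A_{k-1}\subseteq G$ be measurable sets with
\[
\mu(A_0)\cdots\mu(A_{k-1})>C_k\,m(G)^{-c_k}.
\]
Then there is a proper progression with $xg^j\in A_j$ for $0\le j<k$.
\end{theorem}

\begin{corollary}\label{szem}
If a subset $A$ of a non-trivial finite group $G$ contains no proper progression of length $k$, then $|A|\le C_k\,m(G)^{-c_k}|G|$.
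\end{corollary}
\begin{proof}
Take every $A_j$ equal to $A$ in Theorem~\ref{main}, and take $k$th roots.
\end{proof}

\begin{remark}
The step $y^{-1}ty$ in Theorem~\ref{mixing} is not Haar distributed. We therefore obtain the existence of progressions in full generality, but we do not prove the asymptotic formula for the average over all $g\in G$ that Tao conjectured for $\SL_d(\FF_q)$. Our proof uses the classification of finite simple groups.
\end{remark}

The polynomial dependence on $m(G)$ is of the right shape. To express this we introduce a counterpart of the product-free measure of~\cite{BMK}.

\begin{definition}
The progression-free measure $\ap_k(G)$ is the supremum of $\min_j\mu(A_j)$ over all measurable $A_0,\dots,A_{k-1}$ for which no $x,g\in G$ satisfy $xg^j\in A_j$ for all $j$.
\end{definition}

\begin{theorem}\label{bounds}
Let $k\ge3$. There is an absolute constant $c>0$ such that every profinite group with $m(G)\ge2$ satisfies
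\[
c\,m(G)^{-2}\le\ap_k(G)\le C_k\,m(G)^{-c_k}.
\]
Moreover, the following bounds hold for odd primes $p$, $n\ge2$ and $d\ge6$. Here $A^+_{d+1}$ is the group of automorphisms of the $(d+1)$-regular tree that fix a vertex and act evenly on each sphere around it.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{||c|c|c||}
\hline
G&\text{lower bound for }\ap_k(G)&\text{upper bound for }\ap_k(G)\\
\hline
\SL_n(\ZZ_p)&(p-1)/(p^n-1)&C_kp^{-c_k(n-1)}\\
\hline
\Sp_{2n}(\ZZ_p)&(p-1)/(p^{2n}-1)&C_kp^{-c_kn}\\
\hline
A^+_{d+1}&1/(d+1)&C_kd^{-c_k}\\
\hline
\end{array}
\]
\end{theorem}

We briefly describe the method. A simple quotient of $G$ contains a large affine group $\FF\rtimes T$, and in affine groups we prove uniformity by degree lowering. The passage to an affine subgroup, and the pair of linear equations for the frequencies that results, come from Tao's argument for $k=4$~\cite{Tao}. Degree lowering is due to Peluse~\cite{Pel19} and Peluse and Prendiville~\cite{PP}; see also Frantzikinakis~\cite{Fra}. We use it twice, the second time to solve the frequency equations. The main difficulty is that $G$ may be an arbitrarily deep extension of its simple quotients, and that affine subgroups need not lift. We lift $\FF$ to a $p$-group of unbounded class instead, and show that the errors do not accumulate along a normal series. The telescoping used for this is in the spirit of Mossel's invariance principle~\cite{Mos}.

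The sections are arranged as follows. Section~\ref{prel} fixes the notation and introduces uniform triples. Affine groups are treated in Section~\ref{affine}, normal series in Section~\ref{series} and $p$-groups in Section~\ref{pgroups}. Section~\ref{ratios} bounds character ratios in groups with a single simple quotient. Theorems~\ref{uniform}, \ref{mixing} and~\ref{main} are proved in Section~\ref{upper}, and Theorem~\ref{bounds} in Section~\ref{lower}.

\section{Preliminaries and Notations}\label{prel}

Until Section~\ref{upper} all groups are finite, and $\E$ denotes a uniform average. We fix $s\ge2$ and write $\|f\|_{G,T}$ for $\|f\|_{G,T,s}$. The letters $C,c$ denote positive constants that depend at most on $s$ and may change from line to line. Error parameters $\eps$ lie in $(0,1]$.

Let $A$ be an additive abelian group, and let $\cC$ denote complex conjugation. For $u\in A^r$ put
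\[
\Delta_uF(x)=\prod_{\eta\in\{0,1\}^r}\cC^{|\eta|}F(x+\eta\cdot u),\qquad \|F\|_{U^r}^{2^r}=\E_{x,u}\Delta_uF(x).
\]
We use the standard properties of these norms~\cite[Chapter 11]{TV}: the triangle inequality, the Gowers--Cauchy--Schwarz inequality, $\|F\|_{U^2}^4=\sum|\widehat F|^4$, and invariance under multiplication by characters for $r\ge2$. For $u^0,u^1\in A^r$ write $u^{(\eta)}=(u_1^{\eta_1},\dots,u_r^{\eta_r})$. If $b_i$ is $1$-bounded and independent of $u_i$ for $1\le i\le r$, then $r$ applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{box}
\Big|\E_uB(u)\prod_{i=1}^rb_i(u)\Big|^{2^r}\le\E_{u^0,u^1}\prod_\eta\cC^{|\eta|}B(u^{(\eta)}).
\end{equation}
Part (b) of the next lemma is the dual--difference interchange of~\cite{PP}.

\begin{lemma}\label{inter}
Let $r\ge1$, let all the functions below be $1$-bounded, and put $\sigma(u)=u_1+\dots+u_r$.
\begin{enumerate}
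\item[(a)] If $b_i(x,u)$ is independent of $u_i$, then $|\E_{x,u}\Delta_uF(x)\prod_ib_i(x,u)|\le\|F\|_{U^r}$.
\item[(b)] If $F=\E_yF_y$, then
\[
\big|\E_{x,u}\Delta_uF(x)\varphi_u(x)\big|^{2^r}\le\E_{u^0,u^1}\E_{x,y}\,\Delta_{u^0-u^1}F_y\big(x+\sigma(u^1)\big)\prod_\eta\cC^{|\eta|}\varphi_{u^{(\eta)}}(x).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Every factor of $\Delta_uF(x)$ other than $\cC^rF(x+\sigma(u))$ is independent of some $u_i$. For (a), apply~\eqref{box} with $B(u)=\cC^rF(x+\sigma(u))$ and average over $x$. For (b), apply it with $B(u)=\cC^rF_y(x+\sigma(u))\varphi_u(x)$ and average over $x,y$.
\end{proof}

Now let $T$ be an abelian subgroup of a group $G$. For $h\in T^s$ and $\omega\in\{0,1\}^s$ put $h^\omega=\prod h_i^{\omega_i}$, and define
\[
\Lambda((f_\omega))=\E_{x,y\in G}\E_{h\in T^s}\prod_\omega f_\omega(xh^\omega y).
\]
Then $\|f\|_{G,T}^{2^s}=\Lambda((\cC^{|\omega|}f))$. By the Gowers--Cauchy--Schwarz and H\"older inequalities, $\|\cdot\|_{G,T}$ is a seminorm, $|\Lambda((f_\omega))|\le\prod\|f_\omega\|_{G,T}$, and $\|f\|_{G,T}^{2^s}\le\|f\|_2^2$ for $1$-bounded $f$. For $T'\le T$ we have
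\begin{equation}\label{sub}
\|f\|_{G,T}^{2^s}\le\|f\|_{G,T'}^{2^s}\le[T:T']^s\,\|f\|_{G,T}^{2^s}.
\end{equation}
For the first inequality, multiply $h$ by a random element of $(T')^s$ and use the same two inequalities with $h$ fixed. For the second, expand each $1_{T'}(h_i)$ in characters of $T$, write $\chi(h_i)=\chi(ah_i)\overline{\chi(a)}$, and absorb these characters into the vertices of the cube $(ah^\omega)$. Functions on a quotient $G/L$ are identified with $L$-invariant functions on $G$, and the image of $T$ in $G/L$ is again called $T$. This identification preserves $\Lambda$.

For a subgroup $V\le G$ and a representation $\rho$ of $G$, put
\[
P_Vf(x)=\E_{v\in V}f(xv),\qquad\theta_\rho(V)=\dim\rho^V/\dim\rho .
\]
By Schur's lemma, $\E_yP_{y^{-1}Vy}$ acts on the matrix coefficients of an irreducible $\rho$ as the scalar $\theta_\rho(V)$. If $N$ is normal, then $P_Nf=0$ exactly when $f$ is a sum of matrix coefficients of irreducible representations that are non-trivial on $N$.

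\begin{definition}
Let $N\trianglelefteq G$ and let $T\le G$ be abelian. The triple $(G,N,T)$ is $\eps$-uniform if
\begin{enumerate}
\item[(U1)] $\theta_\rho(T)\le\eps$ for every irreducible $\rho$ that is non-trivial on $N$;
\item[(U2)] $\|f\|_{G,T}\le\eps$ for every $1$-bounded $f$ with $P_Nf=0$.
\end{enumerate}
\end{definition}

Uniformity passes from a subgroup to the whole group as follows.

\begin{lemma}\label{transfer}
Let $N\trianglelefteq G$, let $T\le G$ be abelian, and let $(H,Q,T')$ be an $\eps$-uniform triple with $H\le G$ and $T'\le T$. Suppose that $\theta_\rho(Q)\le\eps$ for every irreducible representation $\rho$ of $G$ that is non-trivial on $N$. Then $(G,N,T)$ is $C\eps^c$-uniform.
\end{lemma}
\begin{proof}
Decomposing $\rho|_H$ gives $\theta_\rho(T)\le\theta_\rho(T')\le\theta_\rho(Q)+\eps\le2\eps$. Next let $f$ be $1$-bounded with $P_Nf=0$, and put $f_{x,y}(z)=f(xzy)$ for $z\in H$. By~\eqref{sub},
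\[
\|f\|_{G,T}^{2^s}\le\E_{x,y}\|f_{x,y}\|_{H,T'}^{2^s}\le\E_{x,y}\big(2\eps+\|P_Qf_{x,y}\|_{H,T'}\big)^{2^s}\le C\eps+C\,\E_{x,y}\|P_Qf_{x,y}\|_2^2.
\]
The last average equals $\E_y\|P_{y^{-1}Qy}f\|_2^2$, which is at most $\eps$.
\end{proof}

\section{Uniformity in affine groups}\label{affine}

In this section $\FF$ is a finite field with a non-trivial additive character $\psi$, and $T$ is a finite abelian group, written additively. It acts on $\FF$ through a homomorphism $\alpha:T\to\FF^\times$ whose image has order $\gamma$.

\begin{proposition}\label{aff}
The triple $(\FF\rtimes T,\FF,T)$ is $C\gamma^{-c}$-uniform.
\end{proposition}

Condition (U1) is immediate. In an irreducible representation that is non-trivial on $\FF$, the group $T$ permutes the $\gamma$ eigenspaces of $\FF$ transitively, and a $T$-fixed vector is determined by its component in one of them.

For (U2), identify $\FF\rtimes T$ with $T\times\FF$ as a set. For $(a,h)\in T\times T^s$ put $t_\omega=a+\omega\cdot h$, and call $(a,h)$ a cube. Multiplying out $xh^\omega y$ gives
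\begin{equation}\label{lines}
\Lambda((f_\omega))=\E_{a,h}\E_{b,b'\in\FF}\prod_\omega f_\omega\big(t_\omega,\,b+\alpha(t_\omega)b'\big).
\end{equation}

\subsection{The frequency equations}
For functions $\xi_\omega:T\to\FF$, let $\Sigma$ be the set of cubes on which the values $\xi_\omega(t_\omega)$ are not all zero and
\begin{equation}\label{freq}
\sum_\omega\xi_\omega(t_\omega)=0,\qquad\sum_\omega\alpha(t_\omega)\xi_\omega(t_\omega)=0.
\end{equation}

\begin{lemma}\label{alg}
The set $\Sigma$ has density at most $C\gamma^{-c}$.
\end{lemma}
\begin{proof}
We induct on the number $n\le2^s$ of non-constant functions $\xi_\omega$. If $n=0$, then $(\alpha(h_1),\dots,\alpha(h_s))$ must be a zero of a non-zero multilinear polynomial, so the density is at most $s/\gamma$.

Let $\eps$ be a bound for systems with fewer than $n$ non-constant functions, and let $\xi=\xi_\nu$ be non-constant. Parametrize cubes by $(x,h)$ with $x=t_\nu$, and put $w(x)=\E_h1_\Sigma(x,h)$. Write $\partial_u\xi(x)=\sum_\eta(-1)^{|\eta|}\xi(x+\eta\cdot u)$, and define
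\[
J_r=\E_{x\in T,\,u\in T^r}\Delta_uw(x)\,1[\partial_u\xi(x)=0]=\E_{b\in\FF}\|w\,\psi(b\xi)\|_{U^r}^{2^r}.
\]
Keeping only the first equation of~\eqref{freq} and using the Gowers--Cauchy--Schwarz inequality, we get
\begin{equation}\label{Js}
(\E w)^2\le\E_{x,h}w(x)1_\Sigma(x,h)\le\E_b\E_{a,h}w(t_\nu)\prod_\omega\psi(b\xi_\omega(t_\omega))\le J_s^{1/2^s}.
\end{equation}
At the other end, $J_1=\sum_{\phi\in\FF}(\E w1[\xi=\phi])^2\le\max_\phi\E w1[\xi=\phi]\le\eps$. Indeed, the cubes of $\Sigma$ with $\xi(x)=\phi$ still lie in $\Sigma$ when $\xi_\nu$ is replaced by the constant $\phi$. In view of~\eqref{Js}, it is therefore enough to prove
\begin{equation}\label{Jlow}
J_{r+1}^{2^{r+1}}\le\eps+J_r^{1/2^r}\qquad(r\ge1).
\end{equation}

For $u\in T^r$, choose $\phi(u)\in\FF$ to maximize $\beta(u)=\E_x\Delta_uw(x)1[\partial_u\xi(x)=\phi(u)]$. Then $J_{r+1}\le\E_u\beta(u)$. Apply Lemma~\ref{inter}(b) to $w=\E_h1_\Sigma(\cdot,h)$, with $\varphi_u(x)=\beta(u)1[\partial_u\xi(x)=\phi(u)]$. The left side is $(\E\beta^2)^{2^r}\ge J_{r+1}^{2^{r+1}}$.

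To bound the right side, fix $u^0,u^1$ and put
\[
v=u^0-u^1,\qquad x'=x+\sigma(u^1),\qquad\Phi=\sum_\eta(-1)^{|\eta|}\phi(u^{(\eta)}).
\]
Suppose that $(x,h)$ contributes a non-zero term. The alternating sum of the equations $\partial_{u^{(\eta)}}\xi(x)=\phi(u^{(\eta)})$ is $\partial_v\xi(x')=\Phi$. Also $(x'+\eta\cdot v,h)\in\Sigma$ for every $\eta$. Translating a cube multiplies all the $\alpha(t_\omega)$ by the same scalar. Hence the cube $(x',h)$ satisfies~\eqref{freq} for the system consisting of the constant $\Phi$ at $\nu$ and of $\partial_v\xi_\omega$ at $\omega\ne\nu$. This system has fewer than $n$ non-constant functions, so if $\Phi\ne0$ the average over $(x,h)$ is at most $\eps$. Thus
\[
J_{r+1}^{2^{r+1}}\le\eps+\E_{u^0,u^1}\beta(u^0)1[\Phi=0].
\]
Fix $u^1$ to maximize the last average, and write $u=u^0$. The condition $\Phi=0$ reads $\phi(u)=\sum_{i=1}^r\phi_i(u)$, with $\phi_i$ independent of $u_i$. The average is therefore at most
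\[
\E_{x,u}\Delta_uw(x)1\Big[\partial_u\xi(x)=\sum_i\phi_i(u)\Big]=\E_b\E_{x,u}\Delta_u\big(w\,\psi(b\xi)\big)(x)\prod_i\psi(-b\phi_i(u)).
\]
By Lemma~\ref{inter}(a) this is at most $J_r^{1/2^r}$, which proves~\eqref{Jlow}.
\end{proof}

\subsection{General functions}
Call $f:T\times\FF\to\CC$ an \emph{eigenfunction} if $f(t,v)=w(t)\psi(\xi(t)v)$ for some $\xi:T\to\FF$ and some $1$-bounded $w$. Call $f$ \emph{balanced} if $P_\FF f=0$. An eigenfunction is balanced exactly when $\xi(t)\ne0$ wherever $w(t)\ne0$. Put $K=2^s$ and
\[
[f]_r^{2^r}=\E_t\|f(t,\cdot)\|_{U^r(\FF)}^{2^r}.
\]
For $1$-bounded functions and any vertex $\nu$ we have
\begin{equation}\label{vert}
|\Lambda((f_\omega))|\le[f_\nu]_{K-1}+K^2/\gamma.
\end{equation}
Indeed, outside a set of cubes of density at most $K^2/\gamma$, the scalars $\alpha_\omega=\alpha(t_\omega)$ are distinct. For such a cube, replace $(b,b')$ in~\eqref{lines} by $(b-\sum\alpha_\omega z_\omega,\ b'+\sum z_\omega)$, where the sums run over $\omega\ne\nu$. The factor at $\omega$ is then independent of $z_\omega$, and the argument at $\nu$ is shifted by $\sum(\alpha_\nu-\alpha_\omega)z_\omega$. Now~\eqref{box} gives~\eqref{vert}.

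\begin{proof}[Proof of Proposition~\ref{aff}]
We show that $|\Lambda((f_\omega))|\le C\gamma^{-c}$ whenever the $f_\omega$ are $1$-bounded and one of them is balanced. We induct on the number $n\le K$ of the $f_\omega$ that are not eigenfunctions. If $n=0$, averaging~\eqref{lines} over $b,b'$ imposes~\eqref{freq}, and Lemma~\ref{alg} applies. Let $\eps\ge K^2/\gamma$ be a bound for all smaller values of $n$.

\smallskip\noindent
{\it Case I: some $f_\nu$ is not an eigenfunction, and some $f_\omega$ with $\omega\ne\nu$ is balanced.} Write $\Lambda=\E f_\nu F$, where $F=\E_{h,b'}F_{h,b'}$ and
\[
F_{h,b'}(t,v)=\prod_{\omega\ne\nu}f_\omega\big(t_\omega,\ v+(\alpha(t_\omega)-\alpha(t))b'\big),\qquad t_\omega=t+(\omega-\nu)\cdot h.
\]
Replacing $f_\nu$ by $\overline F$ in~\eqref{vert} gives $|\Lambda|^2\le\|F\|_2^2\le[F]_{K-1}+\eps$. Replacing $f_\nu$ by the eigenfunction $\overline{P_\FF F}$ gives $[F]_1^2\le\eps$, by induction. So it suffices to prove
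\begin{equation}\label{Flow}
[F]_{r+2}^{4^{r+1}}\le\eps+[F]_{r+1}\qquad(r\ge0).
\end{equation}

All differences below are taken in the variable $v$. For $t\in T$ and $u\in\FF^r$, choose $\phi(t,u)$ to maximize the modulus of
\[
\beta(t,u)=\E_v\Delta_uF(t,v)\psi(\phi(t,u)v).
\]
Then $[F]_{r+2}^{2^{r+2}}\le\E|\beta|^2$. For each $t$ apply Lemma~\ref{inter}(b) with $\varphi_u(v)=\overline{\beta(t,u)}\psi(\phi(t,u)v)$; for $r=0$ the inequality is an identity. Averaging over $t$ gives
\[
[F]_{r+2}^{4^{r+1}}\le\E_{u^0,u^1}\Lambda((f'_\omega)).
\]
Here $f'_\omega(t,v)=\Delta_{u^0-u^1}f_\omega(t,v+\sigma(u^1))$ for $\omega\ne\nu$, and $f'_\nu(t,v)=B(t)\psi(\Phi(t)v)$ with
\[
|B(t)|\le|\beta(t,u^0)|,\qquad\Phi(t)=\sum_\eta(-1)^{|\eta|}\phi(t,u^{(\eta)}).
\]
If $f_\omega$ is an eigenfunction, so is $f'_\omega$. The function $f'_\nu1[\Phi\ne0]$ is a balanced eigenfunction, so by induction it contributes at most $\eps$. Hence
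\[
[F]_{r+2}^{4^{r+1}}\le\eps+\E_{t,u^0,u^1}|\beta(t,u^0)|\,1[\Phi(t)=0].
\]
For $r=0$ the last term is at most $\E_t|\E_vF|\le[F]_1$. For $r\ge1$, fix $u^1$ to maximize it, and write $u=u^0$. The condition $\Phi(t)=0$ reads $\phi(t,u)=\sum_i\phi_i(t,u)$, with $\phi_i$ independent of $u_i$. The square of the last term is thus at most
\[
\E_{t,u}\Big|\E_v\Delta_uF(t,v)\prod_i\psi(\phi_i(t,u)v)\Big|^2=\E_{t,z}\E_{v,u}\Delta_u(\Delta_zF)(t,v)\prod_i\psi(-\phi_i(t,u)z).
\]
By Lemma~\ref{inter}(a), this is at most $\E_{t,z}\|\Delta_zF(t,\cdot)\|_{U^r}\le[F]_{r+1}^2$. This proves~\eqref{Flow}.

\smallskip\noindent
{\it Case II: otherwise.} Then $n=1$, and the function $f_\nu$ that is not an eigenfunction is balanced. Write every other $f_\omega$ as the sum of the eigenfunctions $P_\FF f_\omega$ and $f_\omega-P_\FF f_\omega$, and expand. The term containing all the $P_\FF f_\omega$ vanishes, and the remaining terms fall under Case~I.
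\end{proof}

\section{Uniformity along a normal series}\label{series}

The point of the next proposition is that its conclusion does not depend on the length of the series.

\begin{proposition}\label{chain}
Let $1=L_0\le L_1\le\dots\le L_n$ be normal subgroups of $G$, and let $T\le G$ be abelian with $G=L_nT$. If $(G/L_j,L_{j+1}/L_j,T)$ is $\eps$-uniform for every $j<n$, then $(G,L_n,T)$ is $C\eps^c$-uniform.
\end{proposition}
\begin{proof}
An irreducible $\rho$ that is non-trivial on $L_n$ is, for some $j$, trivial on $L_j$ and non-trivial on $L_{j+1}$. This gives (U1). A non-trivial irreducible $\rho$ that is trivial on $L_n$ restricts to a non-trivial character of $T$. So $\theta_\rho(T)\le\eps$ for every non-trivial irreducible $\rho$.

For $\omega\ne\omega'$, the pair $(xh^\omega y,xh^{\omega'}y)$ is distributed as $(z,zy^{-1}ty)$, with $z,y\in G$ and $t\in T$ uniform and independent. Consequently, if all the functions other than $f_\omega,f_{\omega'}$ are $1$-bounded, then
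\begin{equation}\label{pair}
|\Lambda|\le\E|f_\omega(z)|\,|f_{\omega'}(zy^{-1}ty)|\le\|f_\omega\|_1\|f_{\omega'}\|_1+\eps\|f_\omega\|_2\|f_{\omega'}\|_2.
\end{equation}

We claim that if all the functions are $L_j$-invariant, two of them are $d,d'$ with $P_{L_{j+1}}d=0$, and the others are $1$-bounded, then
\begin{equation}\label{two}
|\Lambda|\le C\eps^{1/3}\|d\|_2\|d'\|_2.
\end{equation}
Normalize $\|d\|_2=\|d'\|_2=1$, and put $M=\eps^{-1/3}$. Let
\[
d_1=(1-P_{L_{j+1}})(d1_{|d|\le M}),\quad d_2=d-d_1,\qquad d_1'=d'1_{|d'|\le M},\quad d_2'=d'-d_1'.
\]
All four functions have $L^2$ norm at most $1$. Moreover $|d_1|\le2M$, $|d_1'|\le M$, $\|d_2\|_1\le2/M$ and $\|d_2'\|_1\le1/M$. By (U2) in $G/L_j$, the pair $(d_1,d_1')$ contributes at most $2M^2\eps$. By~\eqref{pair}, the pairs $(d_2,d')$ and $(d_1,d_2')$ together contribute at most $3/M+2\eps$. This proves~\eqref{two}.

Now let $f$ be $1$-bounded with $P_{L_n}f=0$. Put $F_j=P_{L_j}f$ and $d_j=F_j-F_{j+1}$. Expand $\|F_j\|_{G,T}^{2^s}$ by writing $F_j=F_{j+1}+d_j$ at each vertex. A term with exactly one factor $d_j$ vanishes, as one sees by replacing $x$ with $xl$ and averaging over $l\in L_{j+1}$. To a term with at least two such factors we apply~\eqref{two}, using $|d_j|\le2$ at the other vertices. Hence
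\[
\Big|\,\|F_j\|_{G,T}^{2^s}-\|F_{j+1}\|_{G,T}^{2^s}\Big|\le C\eps^{1/3}\|d_j\|_2^2.
\]
We have $F_0=f$ and $F_n=0$. The $d_j$ are orthogonal, so $\sum_j\|d_j\|_2^2\le1$. Summing over $j$ gives (U2).
\end{proof}

\section{Coprime automorphisms of $p$-groups}\label{pgroups}

We can now replace the field in Proposition~\ref{aff} by any $p$-group that has this field as its Frattini quotient.

\begin{proposition}\label{pgp}
Let $T=\langle\tau\rangle$ be a cyclic group of order prime to $p$ acting on a $p$-group $Q$. Suppose that $Q/\Phi(Q)$ is the additive group of $\FF_R$, and that $\tau$ acts on it as multiplication by an element $\lambda$ of order at least $(R-1)/2$. Then $(Q\rtimes T,Q,T)$ is $CR^{-c}$-uniform.
\end{proposition}
\begin{proof}
We may assume that $R=p^n$ is large. Then $\lambda$ generates $\FF_R$ over $\FF_p$, so $Q/\Phi(Q)$ is an irreducible $T$-module. Every non-trivial quotient of $Q$ by a $T$-invariant normal subgroup therefore satisfies the same hypotheses. By Proposition~\ref{chain}, it suffices to find a non-trivial $T$-invariant normal subgroup $M$ of $Q$ such that $(Q\rtimes T,M,T)$ is $CR^{-c}$-uniform. The series is then built by passing to $Q/M$ and repeating.

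A $p'$-automorphism that is trivial on $Q/\Phi(Q)$ is trivial on $Q$~\cite[Theorem 5.1.4]{Gor}. So all eigenvalues of $\tau$ on elementary abelian sections of $Q$ lie in $\FF_R$. Call an eigenvalue \emph{small} if its order is less than $R^{1/8}$. We note that
\begin{equation}\label{orders}
\ord(\lambda^{p^a+1})>R^{1/4}\quad(0\le a<n),\qquad\ord(\lambda^{p^a-1})>R^{1/4}\quad(0<a<n).
\end{equation}
Indeed, replacing $a$ by $n-a$ does not change these orders. For $a\le n/2$ the exponents are positive and at most $2\sqrt R$.

Let $Z$ be the centre of $Q$, and let $\Omega$ be its subgroup of elements of order dividing $p$. By Maschke's theorem $\Omega$ is a semisimple $T$-module. Every composition factor of $Z$ occurs in $\Omega$.

\smallskip\noindent
{\it Case I: some eigenvalue on $\Omega$ is not small.} Let $M\le\Omega$ be an irreducible submodule with this eigenvalue. It is a field on which $T$ acts through a group of at least $R^{1/8}$ scalars. Since $M$ is normal in $Q\rtimes T$, we have $\theta_\rho(M)=0$ for every irreducible $\rho$ that is non-trivial on $M$. Proposition~\ref{aff} and Lemma~\ref{transfer} finish this case.

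\smallskip\noindent
{\it Case II: all eigenvalues on $\Omega$ are small.} As $\lambda$ is not small, $Q\ne Z$. Let $E/Z$ be a minimal non-trivial $T$-invariant subgroup of the centre of $Q/Z$, and put $M=[E,Q]$. The commutator map is bilinear on $E\times Q$, and exhibits $M\le\Omega$ as a non-zero quotient of $(E/Z)\otimes Q/\Phi(Q)$. After a Galois conjugation, there are thus an eigenvalue $\zeta$ on $E/Z$ and a small eigenvalue $\kappa$ on $M$ with $\kappa=\zeta\lambda$. All eigenvalues on $E/Z$ are conjugate to $\zeta$.

Any eigenvalue on $M$ is small, and is conjugate to some $\zeta\lambda^{p^a}=\kappa\lambda^{p^a-1}$ with $0\le a<n$. By~\eqref{orders} we must have $a=0$. Hence $T_0=\langle\tau^{\ord\kappa}\rangle$ acts trivially on $M$. Similarly, an eigenvalue on $[E,E]$ would be small and conjugate to some $\zeta^{p^a+1}=\kappa^{p^a+1}\lambda^{-(p^a+1)}$. This contradicts~\eqref{orders}, so $E$ is abelian.

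The element $\zeta^{\ord\kappa}=\lambda^{-\ord\kappa}$ has order greater than $\sqrt R$, so it generates $\FF_R$. Thus $E/Z\cong\FF_R$ is irreducible even under $T_0$, and it is not a composition factor of $Z$. The isotypic decomposition of $E$ under the $p'$-group $T$ gives $E=Z\times W$, where $W\cong E/Z$ is $T$-invariant. By Proposition~\ref{aff}, the triple $(W\rtimes T,W,T)$ is $CR^{-c}$-uniform.

Let $\rho$ be an irreducible representation of $Q\rtimes T$ that is non-trivial on $M$. Let $\vartheta$ be an irreducible character occurring in $\rho|_Q$, and let $\phi$ be its central character. By Clifford's theorem, $\phi$ is non-trivial on $M=[W,Q]$. The subgroup
\[
\{w\in W:\phi([w,x])=1\text{ for all }x\in Q\}
\]
is proper and $T_0$-invariant, hence trivial. Since $\vartheta(w)=\phi([w,x])\vartheta(w)$ for all $x\in Q$, the character $\vartheta$ vanishes on $W\setminus\{1\}$. So $\theta_\rho(W)=1/R$, and Lemma~\ref{transfer} applies.
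\end{proof}

\section{Character ratios}\label{ratios}

All constants in this section are absolute. We first choose an affine subgroup in each large simple group. We then show that all lifts of its non-trivial translations have small character ratios.

\subsection{Simple groups}
We use the following three results, where $v^S$ denotes a conjugacy class.
\begin{itemize}
\item Liebeck and Shalev~\cite[Theorem 1.1]{LiS}: if $S$ is non-abelian simple and $1\ne v\in S$, then $(v^S)^l=S$ for $l\ge C\log|S|/\log|v^S|$.
\item Larsen and Tiep~\cite[Theorem A]{LT}: if $S$ is simple of Lie type, then $|\chi(v)|\le\chi(1)^{1-c\log|v^S|/\log|S|}$ for all $v\in S$ and all irreducible $\chi$.
\item Larsen and Shalev~\cite[Theorem 1.3]{LaS}, in a special case: if a permutation $v$ of $n$ points has at most $\sqrt n$ fixed points, then $|\chi(v)|\le\chi(1)^{3/4+o(1)}$ as $n\to\infty$, uniformly over the irreducible characters of the symmetric group.
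\end{itemize}

\begin{lemma}\label{simple}
Let $S$ be a non-abelian finite simple group with $m=m(S)$ sufficiently large. There are a subgroup $V\le S$ and an element $t\in N_S(V)$ with the following properties.
\begin{enumerate}
\item[(S1)] $V$ is the additive group of a field $\FF_R$ with $R\ge m^c$, and $t$ acts on it as multiplication by an element of order at least $(R-1)/2$.
\item[(S2)] For $1\ne v\in V$, every element of $S$ is a product of at most $C$ conjugates of $v$.
\item[(S3)] $|\chi(v)|\le m^{-c}\chi(1)$ for $1\ne v\in V$ and every non-trivial irreducible character $\chi$ of $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the classification, $S$ is alternating or of Lie type.

Let $S=\Alt_n$, so that $m=n-1$. Choose a prime $R$ between $\sqrt n/2$ and $\sqrt n$. Let the maps $x\mapsto a^2x+b$ of $\FF_R$, with $a\ne0$, act on $\lfloor n/R\rfloor$ disjoint copies of $\FF_R$ and fix the remaining points. These permutations are even, and they give (S1). A non-trivial translation $v$ has fewer than $\sqrt n$ fixed points and a centralizer of order $e^{O(\sqrt n\log n)}$, which gives (S2). Its class in the symmetric group does not split in $\Alt_n$, so (S3) follows from the bound of Larsen and Shalev.

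Let $S$ be of Lie type over $\FF_q$, of untwisted rank $r$; see~\cite{GLS} for the standard facts used here. We have $|S|\le q^{Cr^2}$ and $m\le q^{Cr}$. If $S$ is a Suzuki group, let $V$ be the centre of a Sylow $2$-subgroup. It has order $q$, and a cyclic group of order $q-1$ permutes its non-trivial elements transitively.

In all other cases, put $e=1$ if $r\le8$ and $e=\lfloor r/4\rfloor$ if $r>8$. Then $S$ contains a central quotient of $\SL_{2e}(q)$. For $r>8$ the group is classical, and one finds this subgroup in the stabilizer of a maximal totally singular subspace, or of a suitable subspace in the linear case. Take $V$ to be the upper unitriangular subgroup of $\SL_2(q^e)\le\SL_{2e}(q)$, and take $t$ to generate the diagonal subgroup of $\SL_2(q^e)$. Then (S1) holds with $R=q^e$.

For $1\ne v\in V$, conjugation by powers of $t$ gives $|v^S|\ge(R-1)/2$. The upper right $e\times e$ block of $v$ is invertible, so conjugation by block diagonal matrices also gives $|v^S|\ge|\SL_e(q)|$. Thus $|v^S|\ge|S|^c$, and this holds for the Suzuki groups as well. Now (S2) and (S3) follow from the first two results above.
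\end{proof}

\subsection{Groups with a single simple quotient}
The reduction to fixed point ratios in the next proof follows a well-known pattern; compare~\cite{LSx}. We use Schreier's conjecture, which says that the outer automorphism group of a finite simple group is solvable and is a consequence of the classification.

\begin{proposition}\label{char}
Let $N$ be a finite group with a unique maximal normal subgroup, and suppose that the quotient $S$ is as in Lemma~\ref{simple}. If $u\in N$ maps to a non-trivial element of $V$, then
\[
|\chi(u)|\le Cm^{-c}\chi(1)
\]
for every non-trivial irreducible character $\chi$ of $N$.
\end{proposition}
\begin{proof}
The group $N$ is perfect, and each of its non-trivial quotients maps onto $S$ and satisfies the same hypotheses. By (S2), some product $w$ of at most $C$ conjugates of $u$ maps to $t$. So $w$ has order at least $(R-1)/2\ge m^c$ in every non-trivial quotient of $N$. This has two consequences.

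\smallskip\noindent
(a) {\it If $N$ acts non-trivially on an elementary abelian $\ell$-group $M$, then $[M:C_M(u)]\ge m^c$.} Put $b=[M:C_M(w)]=|[M,w]|$, so that $b\le[M:C_M(u)]^C$. The order of $w$ on $[M,w]$ is less than $b$. A power of $w$ that is trivial on $[M,w]$ is also trivial on $M/[M,w]$, so it has order at most $\ell\le b$ on $M$. Hence $m^c\le b^2$.

\smallskip\noindent
(b) {\it If $N$ acts non-trivially on $r$ points and $u$ has $r-d$ cycles, then $2^d\ge m^c$.} Indeed, $w$ acts as a product of at most $Cd$ transpositions. So the product of its cycle lengths is at most $2^{Cd}$.

\smallskip
We next show that in any transitive action of $N$ on a set $X$ with $|X|>1$, the proportion of points fixed by $u$ is at most $Cm^{-c}$. Passing to a system of blocks does not decrease this proportion, so we may assume that the action is primitive and faithful. By the O'Nan--Scott theorem~\cite[Theorem 4.1A]{DM} there are four possibilities, where we count the twisted wreath type among the product actions.

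If the action is affine, with socle $M$, the fixed points of $u$ are empty or form a coset of $C_M(u)$. The action on $M$ is non-trivial because $N$ is perfect, and (a) applies.

If $N$ is almost simple, then $N=S$ by Schreier's conjecture. By (S3), the proportion is at most $1/|X|+m^{-c}$, and $|X|>m$.

Suppose that $N$ preserves a product structure $X=Y^r$ with $r\ge2$. It permutes the coordinates transitively, and $u$ has at most $|Y|^{r-d}$ fixed points. So (b) applies.

Finally, suppose that $N$ is of diagonal type, with socle $S_0^r$, $r\ge2$, and that $X$ is the coset space of a diagonal subgroup. The action on the $r$ factors is non-trivial. Otherwise Schreier's conjecture would give $N=S_0^r$, which has several maximal normal subgroups. A tuple in $S_0^r$ represents a fixed point only if $u$ maps it to its multiple by some diagonal element. Given that element, the tuple is determined by one coordinate from each cycle of $u$. So the proportion is at most $|S_0|^{1-d}$, and (b) applies.

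\smallskip
Now let $\rho$ afford $\chi$; we may assume that $\rho$ is faithful and unitary. If $\rho$ is induced from a proper subgroup, then $|\chi(u)|/\chi(1)$ is at most the proportion of its cosets fixed by $u$, and we are done. Otherwise the restriction of $\rho$ to every normal subgroup is isotypic. In particular, abelian normal subgroups lie in the centre $Z$ of $N$.

Let $E/Z$ be a minimal normal subgroup of $N/Z$, and let $\rho|_E$ be a multiple of the irreducible representation $\vartheta$. Then $\rho(u)=A\otimes B$ with $A,B$ unitary and $A\vartheta(e)A^{-1}=\vartheta(ueu^{-1})$ for $e\in E$. Therefore
\[
|\chi(u)|/\chi(1)\le|\tr A|/\dim\vartheta.
\]

Suppose that $E/Z$ is abelian. Then $E$ is nilpotent of class $2$ with centre $Z$. The matrices $\vartheta(e)$, with $e$ running over a transversal of $Z$ in $E$, form a basis of the full matrix algebra. Conjugation by $A$ permutes this basis up to scalars of modulus $1$. Thus $(\dim\vartheta)^2=|E/Z|$ and $|\tr A|^2\le|C_{E/Z}(u)|$. The minimal normal subgroup $E/Z$ is not cyclic, so $N$ acts non-trivially on it, and (a) applies.

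Suppose that $E/Z=S_0^r$ with $S_0$ non-abelian simple. Then $\vartheta$ is a tensor product of $r$ factors of a common dimension $b\ge2$, and $A$ permutes them as $u$ permutes the copies of $S_0$. Hence $|\tr A|\le b^{r-d}$, and (b) applies if $r\ge2$. If $r=1$, Schreier's conjecture shows that $S_0$ is a direct factor of $N/Z$. Since there is only one maximal normal subgroup, $N/Z=S$. Then $|\chi|^2$ is a character of $S$ containing the trivial character once. So $\chi(1)^2>m$, and (S3) gives $|\chi(u)|^2/\chi(1)^2\le1/m+m^{-c}$.
\end{proof}

\section{Upper bound estimates for progressions}\label{upper}

We now construct $T$, lifting its generator through one simple quotient at a time.

\begin{lemma}\label{lift}
Let $G$ be a non-trivial finite group with $m(G)\ge D$, where $D$ exceeds an absolute constant. There is a non-trivial normal subgroup $N$ with the following property. Every element of $G/N$ has a lift $\tau\in G$ such that, for every $s\ge2$, the triple $(G,N,\langle\tau\rangle)$ is $CD^{-c}$-uniform.
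\end{lemma}
\begin{proof}
Let $\pi:G\to S$ be a simple quotient. It is non-abelian, and $m(S)\ge D$. Take $V\cong\FF_R$ and $t$ from Lemma~\ref{simple}, and let $p$ be the characteristic of $\FF_R$. Let $N$ be minimal among the normal subgroups of $G$ with $\pi(N)=S$.

We claim that $N\cap\ker\pi$ is the only maximal normal subgroup of $N$. Any other one maps onto $S$, and so do its $G$-conjugates. If two normal subgroups of $N$ map onto $S$, then so does their commutator subgroup, and hence their intersection. The intersection of all these conjugates would therefore contradict the minimality of $N$.

Given a coset of $N$, choose $y$ in it with $\pi(y)=t$. This element normalizes $X=N\cap\pi^{-1}(V)$. Let $P$ be a Sylow $p$-subgroup of $X$, so that $\pi(P)=V$. By Sylow's theorem, some $\tau\in yX$ normalizes $P$. It lies in the given coset and acts on $V$ as $t$ does. Its $p'$-part $\tau'$ acts on $V$ in the same way; put $T'=\langle\tau'\rangle$.

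Let $Q\le P$ be minimal among the $T'$-invariant subgroups with $\pi(Q)=V$. By Maschke's theorem and minimality, $\pi$ induces an isomorphism $Q/\Phi(Q)\cong V$. Proposition~\ref{pgp} shows that $(QT',Q,T')$ is $CD^{-c}$-uniform.

Let $\rho$ be an irreducible representation of $G$ that is non-trivial on $N$. By Clifford's theorem, all constituents of $\rho|_N$ are non-trivial. Averaging Proposition~\ref{char} over $u\in Q$ gives $\theta_\rho(Q)\le1/R+CD^{-c}$. Now apply Lemma~\ref{transfer}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{uniform}]
Put $D=m(G)$. We may assume that $D$ is large. Every non-trivial quotient $\overline G$ of $G$ has $m(\overline G)\ge D$.

Suppose first that $G$ is finite. Applying Lemma~\ref{lift} to $G$, then to $G/N$, and so on, produces a normal series $1=L_0<\dots<L_n=G$. Start with the identity of $G/L_n$ and lift it successively as in the lemma. We obtain $\tau\in G$ such that every triple $(G/L_j,L_{j+1}/L_j,\langle\tau\rangle)$ is $CD^{-c}$-uniform. Proposition~\ref{chain} gives the theorem with $T=\langle\tau\rangle$. The choice of $\tau$ does not depend on $s$.

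Now let $G$ be profinite. For each open normal subgroup $U$, consider the elements of $G/U$ that generate a subgroup satisfying the bounds $C_sD^{-c_s}$ for all $s$. These sets are finite and non-empty, and they map into one another under the quotient maps. Their inverse limit thus contains some $\tau\in G$; let $T$ be the closure of $\langle\tau\rangle$. The bounds hold for locally constant $f$. They follow in general because $P_Uf\to f$ in $L^1$ and each point $xh^\omega y$ is Haar distributed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mixing}]
By the same approximation we may assume that $G$ is finite. Replace the functions by their means one at a time. It then suffices to bound
\[
\E_{x,y\in G}\E_{a,t\in T}\,w(y,t)\prod_{i=0}^{k-1}f_i(xat^iy),
\]
where $w$ and all the $f_i$ are $1$-bounded and some $f_j$ has mean zero.

Put $L=(k-1)!$ and $e_i=L/(j-i)$ for $i\ne j$. For $z,z_i\in T$, replace $t$ by $t\prod_{i\ne j}z_i^{e_i}$ and $a$ by $az^L\prod_{i\ne j}z_i^{-ie_i}$, and average over these $k$ new variables. The weight $w$ is independent of $z$, and the factor $f_i$ is independent of $z_i$. The factor $f_j$ becomes $f_j(xat^j(z\prod z_i)^Ly)$. By~\eqref{box}, the average has modulus at most $\|f_j\|_{G,T',k}$, where $T'$ is the subgroup of $L$th powers. Since $T$ is cyclic, $[T:T']\le L$. The result now follows from~\eqref{sub} and Theorem~\ref{uniform}.
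\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that the $A_j$ are Borel. Take $x,y\in G$ and $t\in T$ at random, and put $g=y^{-1}ty$. By Theorem~\ref{mixing}, the probability that $xg^j\in A_j$ for all $j$ is at least $\prod\mu(A_j)-C_km(G)^{-c_k}$.

The progression fails to be proper only if $t^j=1$ for some $1\le j<k$. Since $T$ is procyclic, this holds for fewer than $k^2$ elements $t$, a null set if $T$ is infinite. If $T$ is finite, take a function $f$ of modulus $1$ and mean zero on a non-trivial finite quotient of $G$. Parseval's identity gives $\|f\|_{G,T,2}^4\ge1/|T|$, so $1/|T|\le Cm(G)^{-c}$ by Theorem~\ref{uniform}. After adjusting $C_k$ and $c_k$, the required proper progression occurs with positive probability.
\end{proof}

\section{Lower bounds for the progression-free measure}\label{lower}

\begin{proof}[Proof of Theorem~\ref{bounds}]
Let $H$ be a proper open subgroup of $G$. If $x,xg\in H$, then $xg^2\in H$. Taking $A_0=A_1=H$, and the other $A_j$ equal to a different coset, gives $\ap_k(G)\ge1/[G:H]$.

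If $m(G)\ge2$, the image of $G$ in a non-trivial representation of degree $m(G)$ is finite and perfect. Nikolov and Pyber~\cite{NP} proved that a non-trivial finite perfect subgroup of $\mathrm{GL}_m(\CC)$ has a proper subgroup of index $O(m^2)$. This gives the general lower bound. For the table, take $H$ to be the stabilizer of a point of the projective space over $\FF_p$, or of a neighbour of the fixed vertex of the tree.

The general upper bound follows from Theorem~\ref{main}. For the table we combine it with the estimates
\[
m(\SL_n(\ZZ_p))\ge p^{n-1}/3,\qquad m(\Sp_{2n}(\ZZ_p))\ge p^n/3,\qquad m(A_{d+1}^+)\ge d-1,
\]
which are contained in~\cite[Theorem 2 and Section 7]{BMK}.
\end{proof}

\end{document}
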